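\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\renewcommand{\Re}{\operatorname{Re}}

\title{On the non-archimedean Hitchin fibration of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Harmonic maps to buildings define a map from the Berkovich space of the $GL_r$-character variety of a closed Riemann surface to the complex Hitchin base. We prove that it is an affinoid torus fibration over all smooth spectral curves, and that it induces the integral affine structure of the Hitchin system. In the coprime case we determine all of its singular fibers as well. Each is an affinoid domain with good reduction, and the reduction is a moduli space of Stokes data on the spectral curve. The coefficient field may have any characteristic.
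\end{abstract}

\maketitle

\section{Introduction}

Fix a closed Riemann surface $C$ of genus $g\ge2$, a point $p\in C$ and an integer $r\ge2$. Let $K$ be an algebraically closed complete non-archimedean field with $|K^\times|=\mathbb R_{>0}$. The Novikov field is an example, and every non-archimedean field embeds in such a field. We write $O$, $\fm$ and $k$ for the valuation ring, its maximal ideal and the residue field. For $\zeta\in K$ with $\zeta^r=1$, the \textit{character variety}
\[
\cR:=\{(A_1,B_1,\dots,A_g,B_g)\in GL_r^{2g}\mid \textstyle\prod_i A_iB_iA_i^{-1}B_i^{-1}=\zeta I_r\}/\!/GL_r
\]
over $K$ parametrizes semisimple local systems on $C\setminus\{p\}$ with monodromy $\zeta$ around $p$. At irreducible local systems it is smooth of dimension $d:=2r^2(g-1)+2$. The \textit{Hitchin base}
\[
\cA:=\bigoplus_{i=1}^rH^0(C,\omega_C^{\otimes i})
\]
has real dimension $d$. A point $a\in\cA$ defines the \textit{spectral curve} $\Sigma_a\subset T^*C$ by $\lambda^r+a_1\lambda^{r-1}+\dots+a_r=0$, where $\lambda$ is the tautological $1$-form.

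The geometric P=W conjecture of Katzarkov, Noll, Pandit and Simpson \cite{KNPS} identifies, up to homotopy, the Hitchin map near infinity with the map from a complex character variety to its boundary complex. In particular, that complex should be a sphere. Komyo \cite{Kom} verified this consequence in rank two for the five-punctured projective line. Further cases are in \cite{Sim}, \cite{MMS} and \cite{Su}, and Huang and Su have recently proved the conjecture \cite{HS1}, \cite{HS2}.

The conjecture is the homotopical part of a picture from mirror symmetry. Kontsevich and Soibelman expect the mirror of a Lagrangian fibration to be a Berkovich space mapping to the same base, by an affinoid torus fibration away from the discriminant \cite{KS1}. For Hitchin systems they expect the mirror to be a Betti moduli space \cite[Section 8.6]{KS2}. This leads to the following problem for the Berkovich space $\cR^{\an}$, whose points record all degenerations of local systems.

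\begin{prob}
\textit{Find a map $\cR^{\an}\to\cA$ which is an affinoid torus fibration over the smooth spectral curves and induces the affine structure of the Hitchin system. Describe its singular fibers.}
\end{prob}

We call $a\in\cA$ \textit{admissible} if $\Sigma_a$ is integral or if the image of $\zeta$ in $k$ has order $r$. The latter is the coprime case, and there every $a$ is admissible. In Section 5 we define \textit{Stokes data} on $\Sigma_a$. They are finite configurations of flags over $k$, and for smooth $\Sigma_a$ their moduli space is a torsor under $H^1(\Sigma_a,\Gm)$. Here is our main result.

\begin{thm}[Proposition \ref{cont} and Theorems \ref{fiber}, \ref{smooth}, \ref{conn}]\label{main}
\textit{Harmonic maps define a continuous proper surjection $h\colon\cR^{\an}\to\cA$ with the following properties.}
\begin{enumerate}
\item \textit{For every admissible $a$, the fiber $h^{-1}(a)$ is an affinoid domain. Its canonical reduction is the moduli space $\cS_a$ of Stokes data on $\Sigma_a$, which is a smooth connected affine $k$-variety of dimension $d$.}
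\item \textit{Suppose that $\Sigma_a$ is smooth, and let $\gamma_1,\dots,\gamma_d$ be a basis of $H_1(\Sigma_a,\mathbb Z)$. On a small open neighborhood $U$ of $a$, the periods $\Pi=(\int_{\gamma_i}\Re\lambda)_i$ are coordinates, and there is an isomorphism of $K$-analytic spaces
\[
h^{-1}(U)\cong\{z\in(\Gm^d)^{\an}\mid \log|z|\in\Pi(U)\}
\]
under which $\Pi\circ h=\log|z|$.}
\end{enumerate}
\end{thm}

Assertion (1) is a Betti counterpart of the description of Hitchin fibers by sheaves on spectral curves \cite{BNR}. In the coprime case it includes reducible and non-reduced curves, and so it gives a modular meaning to every degeneration.

\begin{cor}\label{cor}
\textit{Assume that $\zeta$ has order $r$ in $k$.}
\begin{enumerate}
\item \textit{Each point of $\cR(K)$ has a canonical limit $(a,W)$ with $a\in\cA$ and $W\in\cS_a(k)$. Every such pair occurs, and the points with a given limit form an open unit polydisc of dimension $d$.}
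\item \textit{The fibers of $h$ are contractible, and $R^ih_*\mathcal F=0$ for every coherent sheaf $\mathcal F$ and $i>0$.}
\item \textit{The locus of unbounded representations in $\cR^{\an}$ has the integral cohomology of $S^{d-1}$.}
\end{enumerate}
\end{cor}

The closest earlier work is that of Huang and Su, over $\mathbb C$. They extend the normalized Hitchin coefficients to the logarithmic boundary \cite[Theorem B]{HS1}. Near smooth \textit{cyclic} spectral curves they find trace coordinates in which this extension is a tropicalization map \cite[Theorem 1.3 and Section 1.7]{HS2}. This is the complex analogue of (2) for those curves, which in rank two are all the smooth ones. Passing from rank one local systems on a smooth spectral curve to local systems on the base is the nonabelianization of \cite{GMN}. Versions over the Novikov field and by Floer theory are in \cite{Kuw} and \cite{CN}. We know of no earlier description of the singular fibers.

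Our method is as follows. For each $a$ we construct one triangulation of $C$ such that every harmonic map with spectral curve $\Sigma_a$ sends each triangle into an apartment. The fiber $h^{-1}(a)$ is then described by the integral points of an explicit $O$-scheme, modulo a group. The special fiber of this scheme consists of Stokes data, and its smoothness comes down to Schur's lemma. Spectral networks are not needed.

\begin{rem}
We do not treat other structure groups, punctures with non-scalar monodromy, or fibers over non-admissible points. Nor do we compare our charts with the wall-crossing construction of \cite{KS2}.
\end{rem}

Section 2 collects the results that we quote. Section 3 defines $h$, and Section 4 constructs the triangulation. Sections 5 and 6 introduce Stokes data and the integral model. Sections 7 and 8 finish the proof, first for smooth and then for singular spectral curves.

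\section{Preliminaries}

A valued extension $L$ of $K$ is \textit{large} if it is algebraically closed and spherically complete. Every valued extension lies in a large one. We write $O_L$ for the valuation ring. Since $O^\times$ is divisible, we can fix a homomorphism $\mathbb R\to K^\times$, $s\mapsto\varpi^s$, with $|\varpi^s|=e^{-s}$. Norms on vector spaces are ultrametric.

We use the following standard facts over a large field. Any two norms on $L^r$ have a common orthogonal basis. An isomorphism $T$ of normed spaces therefore has singular values, and $\|\Lambda^sT\|$ is the product of the $s$ largest. The singular values of the restriction of $T$ to an $s$-dimensional subspace are termwise at most the $s$ largest of $T$. A basis with $\|b_i\|\le c_i$ and $\|b_1\wedge\dots\wedge b_r\|=\prod c_i$ is orthogonal, with $\|b_i\|=c_i$. A decreasing sequence of cosets of open $O_L$-submodules of $L^r$ has nonempty intersection.

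The norms on $L^r$ form a complete Euclidean building, in which a bounded part of an apartment consists of norms with a common orthogonal basis \cite{Par1}. It is the product of $\mathbb R$ and the \textit{reduced building} of norms modulo scaling. Fix a conformal metric on $C$.

\begin{thm}[\cite{KoS1}, \cite{KoS2}, \cite{BDM}]\label{harm}
\textit{Let $\pi_1(C)$ act isometrically on a complete Euclidean building. Assume that, for each $D$, the points moved by at most $D$ by all standard generators form a bounded set. Then there is an energy minimizing equivariant map from the universal cover of $C$. If that set is nonempty for a given $D$, the map is $cD$-Lipschitz, where $c$ depends only on $C$. Outside a closed set of Hausdorff dimension $0$, it is locally a harmonic map into an apartment.}
\end{thm}

The last assertion is due to Gromov and Schoen for locally finite buildings, and to Breiner, Dees and Mese \cite[Theorem 1.1]{BDM} in general. Let $S$ be a closed set of Hausdorff dimension $0$ in a disc. Bounded holomorphic functions extend across $S$. A Lipschitz function which is subharmonic off $S$ is subharmonic. Both facts follow by using cutoff functions $\chi$ around $S$ with $\int|\nabla\chi|\to0$.

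\begin{thm}[\cite{Bos}]\label{bosch}
\textit{Let $I\subset K[x_1,\dots,x_n]$ be an ideal. A solution in $K\langle x\rangle/I$ of a finite system of polynomial equations over $K[x]$ can be approximated arbitrarily well by solutions which converge on some polydisc of radius greater than $1$.}
\end{thm}

The \textit{sheets} of $\Sigma_a$ are the local holomorphic $1$-forms $\lambda_1,\dots,\lambda_r$ whose graphs make up $\Sigma_a$. They are repeated according to their multiplicities $m(\lambda_i)$. Let $B=B(a)$ be the finite set consisting of $p$ and the points where distinct sheets meet. We write $\varphi_i$ for a local primitive of $\Re\lambda_i$, and we always choose the same primitive for equal sheets.

\section{Harmonic norms}

In this section $V$ is a local system over a large field, with monodromy $\zeta$ around $p$. Since $|\zeta|=1$, it makes sense to consider norms of the multivalued flat sections near $p$, and at $p$ itself.

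\begin{dfn}
A \textit{harmonic norm} on $V$ is a family of norms $\|\cdot\|_x$, $x\in C$, with two properties. First, the functions $\log\|v\|$, for nonzero local flat sections $v$, are uniformly Lipschitz. Second, near each point outside a closed set $S$ of Hausdorff dimension $0$, there is a flat basis $b_1,\dots,b_r$ which is orthogonal at every point and for which each $\log\|b_i\|$ is harmonic.
\end{dfn}

The unordered collection of forms $2\partial\log\|b_i\|$ is determined by the singular values of parallel transport. Its symmetric functions are bounded and holomorphic off $S$. So these forms are the sheets of $\Sigma_a$ for a unique $a\in\cA$, which we call the \textit{type} of the norm. A \textit{splitting} over a set $A\subset C$ is a flat basis which is orthogonal at every point of $A$ and satisfies $\log\|b_i\|=\varphi_i$ on $A$.

\begin{lem}\label{unique}
\begin{enumerate}
\item \textit{A harmonic norm of type $a$ on $V$ induces harmonic norms on each local subsystem $V_1$ and on $V/V_1$. The sum of their spectral curves is $\Sigma_a$.}
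\item \textit{Two harmonic norms on $V$ have the same type. The norm of the identity map from one to the other is constant on $C$.}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\eta$ be a local flat generator of $\det V_1$. The function $u=\log\|\eta\|$ is Lipschitz. In a splitting we have $u=\max_J(\log|\eta_J|+\sum_{i\in J}\varphi_i)$, so $u$ is subharmonic. The form $du$ is globally defined. Hence the positive measure $\Delta u$ has total mass zero, and $u$ is harmonic.

Choose $J$ attaining the maximum at a point $x\notin S$. By the maximum principle, $J$ attains it near $x$. By Cramer's rule, $V_1$ has a basis $b_j+\sum_{i\notin J}c_{ij}b_i$, $j\in J$, with $|c_{ij}|e^{\varphi_i}\le e^{\varphi_j}$ near $x$. Together with the $b_i$, $i\notin J$, this is again a splitting, and (1) follows.

(2) For each $s$, the function $\log\|\Lambda^s\mathrm{id}\|$ is Lipschitz on $C$. Off the two exceptional sets it is locally a maximum of harmonic functions. So it is subharmonic, and hence constant.

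Take splittings for both norms near a point $x$, with functions $\varphi_i$ and $\varphi_i'$. Gaussian elimination with complete pivoting orders the two bases so that the leading $s\times s$ minor $\delta_s$ of the transition matrix realizes $\|\Lambda^s\mathrm{id}\|_x$ for every $s$. Then the harmonic function $\log|\delta_s|+\sum_{i\le s}(\varphi_i'-\varphi_i)$ has a maximum at $x$, so it is constant. Therefore $d\varphi_s=d\varphi_s'$ for all $s$.
\end{proof}

For local fields, compare the uniqueness results of \cite{DM}.

\begin{prop}\label{exist}
\textit{Every semisimple $V$ has a harmonic norm. Suppose that all words of length at most $2r$ in $A_i^{\pm1},B_i^{\pm1}$ have eigenvalues of absolute value at most $e^D$. Then the norm can be chosen $c'D$-Lipschitz, where $c'$ depends only on $C$ and $r$.}
\end{prop}

\begin{proof}
By taking orthogonal sums, we may assume that $V$ is irreducible. We first bound the joint spectral radius (compare \cite{Bre}). By Shirshov's height theorem, each word $w$ in the given matrices is an integral combination of products $w_1^{n_1}\cdots w_l^{n_l}$ of the same length $|w|$, with $|w_i|\le2r$ and $l$ bounded. By the Cayley--Hamilton theorem, $e^{-D|w|}\|w\|$ is then bounded for any fixed norm. For the new norm $\sup_we^{-D|w|}\|wv\|$, the generators and their inverses have operator norm at most $e^D$.

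By Burnside's theorem, finitely many words span $\mathrm{End}(L^r)$. So if the generators have bounded operator norms for a set of norms, then so do all matrix units. Such a set is bounded in the reduced building, and Theorem \ref{harm} applies there. For the factor $\mathbb R$ we use the harmonic function with periods $\log|\det|$.
\end{proof}

The next two lemmas adapt the study of non-critical paths in \cite{KNPS} to sheets with multiplicities. For a straight segment $\gamma$ in a chart of $C\setminus\{p\}$, let $T_\gamma$ be the parallel transport, and let $\mu_1\ge\dots\ge\mu_r$ be the numbers $\Re\lambda_i(\dot\gamma)$.

\begin{lem}\label{path}
\textit{For a harmonic norm,
\begin{equation}\label{growth}
\log\|\Lambda^sT_\gamma\|\le\int(\mu_1+\dots+\mu_s)\,dt.
\end{equation}
Equality holds if $s=r$, or if $\mu_s>\mu_{s+1}$ along $\gamma$.}
\end{lem}

\begin{proof}
Almost every translate of $\gamma$ misses $S$, so by continuity we may assume that $\gamma$ does. The inequality and the case $s=r$ are clear in local splittings.

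Suppose that $\mu_s>\mu_{s+1}$. Each local splitting has a unique basis vector of $\Lambda^sV$ growing at the top rate $\mu_1+\dots+\mu_s$. Let $v$ be this vector at the initial point, and suppose that $\log\|v\|$ grows at the top rate up to time $t_0>0$. Near $t_0$ it is a maximum of finitely many terms, of which at most one has the top rate. A slower term cannot attain the maximum at $t_0$, because it would exceed $\log\|v\|$ just before $t_0$. So $v$ keeps the top rate after $t_0$, and hence along all of $\gamma$.
\end{proof}

In particular, the Lipschitz constant of a harmonic norm is bounded in terms of its type. Moreover, $\log\|\Lambda^sT_\gamma\|$ is concave in $s$. If distinct sheets give distinct values $\mu_i$ along $\gamma$, then the right side of (\ref{growth}) is linear in $s$ between consecutive gaps. In that case equality at the gaps forces equality for all $s$.

A \textit{spindle} for $a$ is a closed parallelogram in a chart of $C\setminus B$, with opposite corners $P,Q$, which has the following property. For any two distinct sheets, $\Re(\lambda_i-\lambda_j)$ has one and the same strict sign on the two side vectors issuing from $P$, throughout the parallelogram. Every point of $C\setminus B$ is interior to a spindle.

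\begin{lem}\label{spindle}
\textit{Suppose that a family of norms on a spindle satisfies equality in \textup{(\ref{growth})} for all $s$, on the segments $Py$ and $yQ$, for every point $y$ of the spindle. Then it has a splitting over the spindle. This applies to every harmonic norm of type $a$.}
\end{lem}

\begin{proof}
Order the sheets by decreasing growth rate from $P$ to $Q$. Choose a basis which is orthogonal at both $P$ and $Q$. By the hypothesis for $PQ$, we may order and scale it so that $\log\|b_i\|=\varphi_i$ at these two points.

The volume of $V_s=\langle b_1,\dots,b_s\rangle$ grows by the largest possible factor from $P$ to $Q$. So it does on each of $Py$ and $yQ$. On each segment, the singular values on $V_s$ are therefore the $s$ largest ones, and $\log\|b_s\|$ increases at least as much as $\varphi_s$. The total increases agree, so $\log\|b_s\|_y=\varphi_s(y)$. Orthogonality at $y$ follows from the determinant.
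\end{proof}

We also need ultralimits, as in \cite{Par2}. Let $V_j$, $j\in J$, be local systems over large fields $L_j$, with harmonic norms whose types $a_j$ are bounded. Let $\omega$ be an ultrafilter on $J$. The bounded families in $\prod L_j$, modulo those tending to $0$ along $\omega$, form a valued extension of $K$. Trivialize each $V_j$ by an orthonormal basis at a base point. The Lipschitz bound shows that the monodromy matrices and the norms have limits over this field, and that a limit of orthonormal bases is orthonormal. After extending scalars to a large field, we obtain a normed local system $V_\omega$.

\begin{lem}\label{limit}
\textit{The norm on $V_\omega$ is harmonic of type $a=\lim_\omega a_j$.}
\end{lem}

\begin{proof}
The Lipschitz bound and (\ref{growth}) pass to the limit. On a spindle for $a$, each gap $\mu_s>\mu_{s+1}$ persists for $\omega$-almost all $a_j$. So equality holds in the limit at the gaps, and then for all $s$ by concavity. Lemma \ref{spindle} gives splittings near all points outside $B(a)$.
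\end{proof}

A point $x\in\cR^{\an}$ is represented by a semisimple local system over a large field. We define $h(x)$ to be the type of a harmonic norm on it. Harmonic norms are preserved by extension of scalars, so $h(x)$ is well defined by Lemma \ref{unique} (2). By Lemma \ref{unique} (1), a harmonic norm on a non-semisimple representative of $x$ also has type $h(x)$.

\begin{prop}\label{cont}
\textit{The map $h\colon\cR^{\an}\to\cA$ is continuous and proper.}
\end{prop}

\begin{proof}
Let $x_j\to x$ along an ultrafilter $\omega$. We may assume that the $x_j$ lie in a compact neighborhood of $x$. Then the $h(x_j)$ are bounded, by Proposition \ref{exist}. The limit $V_\omega$ represents $x$, so $h(x)=\lim_\omega h(x_j)$ by Lemma \ref{limit}. Thus $h$ is continuous.

If $h(x)$ is bounded, then so are the entries of $A_i^{\pm1},B_i^{\pm1}$ in an orthonormal basis. Hence the preimage of a bounded set lies in the image of a compact set.
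\end{proof}

\section{A triangulation of the curve}

Fix $a\in\cA$. Let $z$ be a coordinate centered at a point $v\in C$. For distinct sheets, $\int_v(\lambda_i-\lambda_j)$ is a Puiseux series $cz^\nu+\cdots$ with $c\ne0$ and $\nu\ge1$. We call $\nu$ the \textit{order} of the pair. A direction $\theta$ is \textit{critical} if $\Re(ce^{\sqrt{-1}\nu\theta})=0$ for some pair. Let $\nu(v)$ be the largest order, or $1$ if all sheets are equal. For $v\notin B$ we have $\nu(v)=1$.

\begin{prop}\label{triang}
\textit{There is a triangulation of $C$, with $B$ among its vertices, such that:}
\begin{enumerate}
\item \textit{for distinct sheets, $\varphi_i-\varphi_j$ is strictly monotone on each edge;}
\item \textit{at each vertex $v$, the edges have non-critical directions and the corners have angles less than $\pi/\nu(v)$;}
\item \textit{every harmonic norm of type $a$, over any large field, has a splitting over each closed face.}
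\end{enumerate}
\end{prop}

\begin{proof}
In Step 1 we construct the triangulation. This settles everything except (3) for the faces which meet $B$. Those are treated in Steps 2 and 3.

\textbf{Step 1}. Give $C\setminus B$ a conformal metric with cylindrical ends, using the coordinate $w=\log z$ near each point of $B$. By the Puiseux expansions, the line fields $\ker\Re(\lambda_i-\lambda_j)$ are uniformly Lipschitz for this metric. So there is a radius $\rho>0$ such that every ball of radius $\rho$ lies in a spindle.

We use Thurston's jiggling argument \cite{Thu}. Take a geodesic triangulation of $C\setminus B$ with edge lengths comparable to $\epsilon$ and angles bounded below independently of $\epsilon$. In the ends, take it periodic, with evenly spaced circles $\Re w=\mathrm{const}$ as edge cycles. Move the vertices one at a time, within discs whose radius is a small fixed multiple of $\epsilon$. We require each edge to a previously placed vertex to make an angle at least $\delta$ with all the line fields at that vertex. In the ends, we also require $\operatorname{Im}w$ to stay at distance at least $\delta\epsilon$ from the critical directions of the corresponding point of $B$.

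These conditions exclude a fraction $O(\delta)$ of each disc. So they can be met with $\delta>0$ independent of $\epsilon$. For $\epsilon\ll\delta$, each edge is transverse to all the line fields and each face lies in a spindle.

Cut each end along an edge cycle, and join the vertices of that cycle to the point of $B$ by rays $\operatorname{Im}w=\mathrm{const}$. If the cut is far enough out, then the rays are transverse to the line fields. So are all translates of the edges of the cycle further into the end. For small $\epsilon$ this gives (1) and (2). Lemma \ref{spindle} gives (3) for the faces which do not meet $B$.

\textbf{Step 2}. For a compact subset $A$ of a face, put
\[
\fg_A=\{(g_{ij})\in M_r(L)\mid |g_{ij}|e^{\varphi_i-\varphi_j}\le1\text{ on }A\}.
\]
If a splitting over $A$ with the given $\varphi_i$ exists, then all such splittings form a torsor under $\fg_A^\times$. The \textit{diagonal blocks} of a matrix consist of the entries with $\lambda_i=\lambda_j$.

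Let $\Delta$ be a face with a vertex $v\in B$. Then $\Delta\setminus\{v\}$ is a half-strip, swept out by the translates $\tau_t$, $t\ge0$, of its outer edge. Let $A_n$ be the union of the $\tau_t$ with $t\le n\epsilon$. We construct a splitting over $A_n$ by induction. The next slab $A'=\bigcup_{n\epsilon\le t\le(n+1)\epsilon}\tau_t$ lies in a spindle, so it has a splitting. With $\tau=A_n\cap A'$, it suffices to prove
\begin{equation}\label{factor}
\fg_\tau^\times=\fg_{A_n}^\times\cdot\fg_{A'}^\times .
\end{equation}

For distinct sheets, the maximum of $\varphi_i-\varphi_j$ on $\tau_t$ is attained on the same boundary ray for all $t$, and is monotone in $t$. So its maximum on $\tau$ equals its maximum on $A_n$ or its maximum on $A'$. Hence each single entry of an element of $\fg_\tau$ belongs to $\fg_{A_n}$ or to $\fg_{A'}$.

Let $y$ be the midpoint of $\tau$. By strict monotonicity on $\tau$, there is $\kappa<1$ such that all entries of elements of $\fg_\tau$ outside the diagonal blocks have operator norm at most $\kappa$ at $y$. Thus a unit of $\fg_\tau$ has the form $l(1+x)$, where $l$ is a block diagonal unit and $\|x\|_y\le\kappa$. Divide the entries of $x$ to write $x=x'+x''$ with $x'\in\fg_{A_n}$ and $x''\in\fg_{A'}$. Then
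\[
(1+x')^{-1}(1+x)(1+x'')^{-1}=1+x_1,\qquad x_1\in\fg_\tau,\quad\|x_1\|_y\le\kappa^2 .
\]
Repeating this gives convergent products, which proves (\ref{factor}).

\textbf{Step 3}. Let $b^{(n)}$ be a splitting over $A_n$. After a block diagonal change, we may assume that the transition matrix from $b^{(0)}$ to $b^{(n)}$ has identity diagonal blocks. Take $y$ and $\kappa$ as above for $\tau_0$. For each $i$, the sets
\[
\{u\mid \log\|u\|\le\varphi_i\text{ on }A_n,\ \ \|u-b_i^{(0)}\|_y\le\kappa e^{\varphi_i(y)}\}
\]
form a decreasing sequence of cosets of open submodules, and the $n$-th one contains $b_i^{(n)}$. Choose $b_i$ in their intersection. Then $\log\|b_1\wedge\dots\wedge b_r\|=\sum\varphi_i$ holds at $y$, and therefore on $\Delta$. So $(b_i)$ is a splitting over $\Delta\setminus\{v\}$, and by continuity over $\Delta$.
\end{proof}

\section{Stokes data}

Fix a triangulation as in Proposition \ref{triang}, and a face $\Delta_0$ with vertex $p$. For an edge $e$ leaving a vertex $v$, order the distinct sheets over $e$ by the value of $\Re\lambda$ on the outgoing direction.

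\begin{dfn}
A \textit{Stokes datum} on $\Sigma_a$ over a $k$-algebra consists of the following.
\begin{itemize}
\item A projective module $W_v$ of rank $r$ for each vertex $v$.
\item For each edge leaving $v$, an increasing filtration of $W_v$ indexed by the distinct sheets, with $\gr_\lambda W_v$ projective of rank $m(\lambda)$.
\item For each edge $vw$, isomorphisms $\gr_\lambda W_v\cong\gr_\lambda W_w$.
\end{itemize}
We impose two conditions.
\begin{enumerate}
\item The two filtrations at each corner locally admit a common splitting $W_v=\bigoplus_\lambda W_\lambda$, indexed by the distinct sheets over the face. This identifies their graded pieces, independently of the splitting.
\item The composite of the identifications around a face is the identity, except around $\Delta_0$, where it is $\zeta$.
\end{enumerate}
A \textit{morphism} is a collection of linear maps at the vertices which preserves the filtrations and commutes with the edge isomorphisms.
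\end{dfn}

The direction around $\Delta_0$ is chosen to match the monodromy convention at $p$ in Lemma \ref{special}. The graded pieces form a local system on the reduced spectral curve, away from the points over the vertices and over one point of $\Delta_0$. At a vertex, the datum is a configuration of flags of the kind attached to a Legendrian braid in \cite{STZ}. For $a=0$, a Stokes datum is just a twisted local system over $k$.

The next lemma is a variant of the splitting of Stokes filtrations; see \cite{Boa}.

\begin{lem}\label{split}
\textit{Each corner has a canonical common splitting. It commutes with base change and is preserved by all morphisms.}
\end{lem}

\begin{proof}
We work on the universal cover of the circle of directions at $v$. Each non-critical $\theta$ orders the sheets. By Proposition \ref{triang} (2), two sheets change their order at most once in a corner. So a common splitting at that corner defines a filtration $F_\theta$ for each non-critical $\theta$ in it. This filtration is independent of the splitting and is preserved by morphisms. Given a non-critical $\theta_0$, we construct a functorial splitting of all $F_\theta$ with $\theta_0\le\theta\le\theta_0+\pi/\nu(v)$. We use induction on the number of distinct sheets.

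Let $\nu$ be the smallest order of a pair. Put two sheets in the same class if their order exceeds $\nu$. The classes are intervals for each ordering, so $F_\theta$ has a coarsening $G_\theta$ indexed by the classes. On $[\theta_0,\theta_0+\pi/\nu]$, any two classes change their order exactly once.

We claim that the $G_\theta$ on this interval have a common splitting. Suppose that we have one up to $\theta$, and let $\theta'$ lie just past the next critical direction. Let $U_\theta$ be the group of block unipotent matrices for the ordering at $\theta$. Our splitting differs from a common splitting of $G_\theta$ and $G_{\theta'}$ by an element of $U_\theta$. Since no pair crosses twice, every root of $U_\theta$ is a root of $U_{\theta_0}$ or of $U_{\theta'}$. Hence
\[
U_\theta=(U_\theta\cap U_{\theta_0})(U_\theta\cap U_{\theta'}).
\]
The first factor preserves all the earlier filtrations, so we can correct our splitting by it. This proves the claim.

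The orderings at the two ends of the interval are opposite. So the summand for a class $\alpha$ must be
\begin{equation}\label{inter}
W_\alpha=G_{\theta_0,\alpha}\cap G_{\theta_0+\pi/\nu,\alpha}.
\end{equation}
This is functorial. Finally, each $F_\theta$ induces a filtration of $W_\alpha\cong\gr_\alpha^{G_\theta}$, and we apply the induction hypothesis to these.
\end{proof}

\begin{lem}\label{schur}
\textit{Let $a$ be admissible. Over an algebraically closed field, every nonzero morphism of Stokes data on $\Sigma_a$ is an isomorphism. In particular, every endomorphism is scalar.}
\end{lem}

\begin{proof}
By Lemma \ref{split}, at each corner a morphism is the direct sum of its graded maps. Their ranks are constant on each irreducible component of $\Sigma_a$. This settles the case of integral $\Sigma_a$.

In general, it shows that the kernel is a Stokes datum with smaller multiplicities, of some rank $r'<r$. Its determinant is a rank one local system on the $1$-skeleton. The monodromy is $\zeta^{r'}$ around $\Delta_0$ and trivial around the other faces. Hence $\zeta^{r'}=1$ in $k$. If $\zeta$ has order $r$ in $k$, then $r'=0$.
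\end{proof}

\section{An integral model of the character variety}

For each face $\Delta$, choose primitives $\varphi_i$, and let $E_\Delta$ be $K^r$ with the norms $\max_i|c_i|e^{\varphi_i(x)}$, $x\in\Delta$. For a closed cell $\sigma\subset\Delta\cap\Delta'$, let $\Hom_\sigma(E_\Delta,E_{\Delta'})$ be the module of linear maps of norm at most $1$ on $\sigma$. It is free of rank $r^2$ over $O$. We consider the following smooth affine $O$-schemes.
\begin{itemize}
\item For a face $\Delta$, the unit group $G_\Delta$ of $\Hom_\Delta(E_\Delta,E_\Delta)$.
\item For an edge $e=\Delta\cap\Delta'$, the scheme $I_e$ of isomorphisms in $\Hom_e(E_\Delta,E_{\Delta'})$.
\item For a vertex $v$, the unit group $G_v\cong GL_r$ of $\Hom_v(E_\Delta,E_\Delta)$, for one chosen face $\Delta$ at $v$.
\end{itemize}
Composition around the vertices defines $\mu\colon\prod_eI_e\to\prod_vG_v$.

Let $Z$ be the fiber of $\mu$ over the point whose component is $\zeta$ at $p$ and $1$ at all other vertices. The group $G=\prod_\Delta G_\Delta$ acts on $Z$ through $H=G/\Gm$. Similar spaces of lattices on a triangulated disc appear in \cite{FKK}. The generic fiber $Z_K$ parametrizes twisted local systems with a basis on each face. So there is a morphism $Z_K\to\cR$, which is smooth at irreducible local systems.

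\begin{lem}\label{points}
\textit{For a large field $L$, the set $Z(O_L)/G(O_L)$ is the set of isomorphism classes of local systems over $L$ with a harmonic norm of type $a$.}
\end{lem}

\begin{proof}
A harmonic norm gives such an orbit by Proposition \ref{triang} (3). Conversely, a point $(g_e)\in Z(O_L)$ glues the $E_\Delta$ to a local system with a Lipschitz family of norms. At an interior point of $e$, the entries of $g_e^{\pm1}$ outside the diagonal blocks have norm less than $1$, by strict monotonicity. The other entries have constant norm. So the splitting on a face extends slightly across the interior of $e$. The norm is therefore harmonic, with the vertices as exceptional set.
\end{proof}

\begin{lem}\label{special}
\textit{The stack $[Z_k/G_k]$ is the stack of Stokes data on $\Sigma_a$. If $a$ is admissible, then $Z$ is smooth over $O$ along $Z_k$, and $Z_k$ is an $H_k$-torsor over a smooth affine $k$-scheme $\cS_a$ of pure dimension $d$.}
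\end{lem}

\begin{proof}
At a vertex $v$ of $\Delta$, the unit ball of $E_\Delta$ has the basis $\varpi^{\varphi_i(v)}b_i$, where $(b_i)$ is the standard basis. These bases give the three reductions standard filtrations and standard edge isomorphisms.

The module $\Hom_e$ has a basis of rescaled matrix units. A unit in a diagonal block has norm $1$ at both ends of $e$. Any other unit has norm $1$ at exactly one end, namely the end whose filtration it preserves. So $\Hom_e\otimes k$ is the space of pairs of filtered maps at the two ends which induce the same graded map.

Likewise, for distinct sheets, $\varphi_i-\varphi_j$ attains its maximum on a face at exactly one vertex, by the maximum principle and monotonicity on the edges. This is the vertex from which it decreases along both edges. So $\Hom_\Delta\otimes k$ is the space of triples of maps which preserve both filtrations at each corner and induce the same graded map.

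Call a \textit{framing} of a Stokes datum at $\Delta$ an isomorphism of its restriction to $\Delta$ with the standard one. For $\Delta_0$, we insert the factor $\zeta$ along one side at $p$. By the two conditions on Stokes data, the framings form a torsor under $G_{\Delta,k}$. Comparing framings across the edges identifies framed Stokes data with points of $Z_k$. This proves the first assertion.

Let $a$ be admissible. Each $g_e$ occurs in $\mu$ once with exponent $1$ and once with exponent $-1$. So $\mu$ takes values in the smooth hypersurface $\prod_v\det=1$. At a point of $Z_k$, the differential of $\mu$ sends pairs $(\xi_{e,v},\xi_{e,w})\in\Hom_e\otimes k$ to $(\sum_{e\ni v}\pm\xi_{e,v})_v$, with opposite signs at the two ends of each edge.

A family $(\eta_v)$, $\eta_v\in\mathrm{End}\,W_v$, annihilates the image under the trace pairing exactly when $\operatorname{tr}(\eta_v\xi_{e,v})=\operatorname{tr}(\eta_w\xi_{e,w})$ for all such pairs. This says that $\eta_v$ and $\eta_w$ preserve the filtrations of $e$ and induce the same graded map. Thus the cokernel is dual to the space of endomorphisms of the Stokes datum, which is a line by Lemma \ref{schur}. Hence $\mu$ is smooth along $Z_k$ as a map to the hypersurface, and so $Z$ is smooth there. If $n_0,n_1,n_2$ are the numbers of vertices, edges and faces, then
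\[
\dim Z_k-\dim H_k=(r^2n_1-r^2n_0+1)-(r^2n_2-1)=d.
\]

Write $G_k=M\ltimes U$, where $M$ is the block diagonal subgroup. The unipotent group $U$ acts simply transitively on the choices of common splittings at all corners. Let $Y\subset Z_k$ be the closed subscheme on which the splittings given by the framings are those of Lemma \ref{split}. Then $Z_k\cong U\times Y$, so $Y$ is smooth and affine. The reductive group $M/\Gm$ acts on $Y$ with trivial scheme-theoretic stabilizers, by Lemma \ref{schur}. The quotient of such an action is affine, and the quotient map is a torsor \cite{BR}. This quotient is $\cS_a$.
\end{proof}

We shall see in Sections 7 and 8 that $\cS_a$ is nonempty and connected.

\begin{thm}\label{fiber}
\textit{For admissible $a$, the fiber $h^{-1}(a)$ is an affinoid domain in $\cR^{\an}$ with canonical reduction $\cS_a$.}
\end{thm}

\begin{proof}
Over $O/\varpi^n$, the scheme $Z$ is smooth and $H$ acts freely. So the quotient is a smooth algebraic space. Its reduction $\cS_a$ is affine, and hence the quotient is affine \cite[Tag 07VT]{Sta}. Passing to the limit, we obtain a smooth affine formal $O$-scheme with special fiber $\cS_a$. Its generic fiber $F$ is a smooth affinoid space of dimension $d$ with canonical reduction $\cS_a$. For large $L$ we have $F(L)=Z(O_L)/H(O_L)$.

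Regular functions on $\cR$ are invariant, so they descend and define $\Phi_0\colon F\to\cR^{\an}$. By Lemma \ref{points}, the image is $h^{-1}(a)$. The local systems in this image are irreducible. This follows from Lemma \ref{unique} (1) if $\Sigma_a$ is integral, and from determinants in the coprime case. Since $Z_K\to\cR$ is smooth there, $\Phi_0$ is surjective on tangent spaces. The dimensions agree, so $\Phi_0$ is an isomorphism on completed local rings at $K$-points.

Suppose that two points of $Z(O_L)$ give isomorphic local systems. By Lemma \ref{unique} (2), we can scale the isomorphism so that its norm is $1$ everywhere. It then lies in $\prod_\Delta\Hom_\Delta\otimes O_L$ and reduces to a nonzero morphism of Stokes data. By Lemma \ref{schur}, it lies in $G(O_L)$. So $\Phi_0$ is injective on $K$-points.

The image of $\Phi_0$ lies in the intersection of $\cR^{\an}$ with a large polydisc, which is affinoid. An injective map of affinoid spaces which is an isomorphism on completed local rings is an isomorphism onto an affinoid domain \cite[Sections 7.3.3 and 8.2.1]{BGR}.
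\end{proof}

In particular, $\cS_a$ does not depend on the triangulation.

Next we study $h$ near a fiber. Let $\gamma$ be a closed path in the reduced curve of $\Sigma_a$ which avoids the points over the vertices. Let $m$ be the multiplicity of its component. Cover its projection by a cyclic chain of spindles with overlapping interiors.

Suppose that $a'$ is close to $a$ and has the same number of distinct sheets. Then these are still spindles for $a'$, and $\gamma$ deforms to a path in $\Sigma_{a'}$. Put $\Pi_\gamma(a')=\int_\gamma\Re\lambda$. Given $V$ with a harmonic norm of type $a'$, choose a splitting on each spindle. Let $z_\gamma(V)$ be the product of the determinants of those diagonal blocks of the transition matrices which are selected by $\gamma$. Then
\begin{equation}\label{abs}
\log|z_\gamma(V)|=m\,\Pi_\gamma(a').
\end{equation}

At a point interior to the domains of two splittings, the entries of the transition matrix outside the diagonal blocks have norm less than $1$, by the maximum principle. So, up to a factor congruent to $1$, the number $z_\gamma(V)$ is independent of the splittings and of the cover. For $a'=a$ it can therefore be computed from the matrices $g_e$. It follows that $\varpi^{m\Pi_\gamma(a)}z_\gamma$ reduces to an invertible regular function $\bar z_\gamma$ on $\cS_a$. Up to a constant, this is the determinant of the holonomy of the graded pieces.

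There is a smooth affine $O$-scheme $\cY$ with special fiber $\cS_a$ \cite[Tag 07M8]{Sta}. Take any such $\cY$. Smooth affine formal lifts are unique up to isomorphism, so we may identify $F$ with the affinoid domain of integral points in $\cY_K^{\an}$.

\begin{prop}\label{near}
\textit{There is an open immersion $\Phi$ of a neighborhood of $F$ in $\cY_K^{\an}$ into $\cR^{\an}$, with $\Phi(F)=h^{-1}(a)$ and the following property. Let $f\in\mathcal O(\cY)$ lift $\bar z_\gamma$. Then
\begin{equation}\label{period}
\log|f(t)|=m\bigl(\Pi_\gamma(h\Phi(t))-\Pi_\gamma(a)\bigr)
\end{equation}
for all $t$ near $F$ such that $h\Phi(t)$ has the same number of distinct sheets as $a$.}
\end{prop}

\begin{proof}
Apply Theorem \ref{bosch} to the equations of $\cR$. This approximates $\Phi_0$ by a morphism $\Phi$ defined near $F$. By the Gerritzen--Grauert theorem, $h^{-1}(a)$ is a finite union of rational domains. On each of them, analytic functions are uniform limits of rational ones. So, for a close enough approximation, $\Phi$ maps $F$ into $h^{-1}(a)$, and $\Phi_0^{-1}\Phi$ moves each coordinate of $\cY$ by less than $1$. Thus $\Phi_0^{-1}\Phi$ is an automorphism of $F$ which reduces to the identity.

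At each point of $F$, the morphism $\Phi$ is then \'etale with trivial extension of completed residue fields. So it is a local isomorphism there \cite[Theorem 3.4.1]{Ber1}. It is injective on the compact set $F$, and hence on a neighborhood of $F$.

Suppose that (\ref{period}) fails at points $t_j$ whose coordinates have absolute value at most $1+1/j$. Then $h\Phi(t_j)\to a$ by Proposition \ref{cont}. Regard $t_j$ as a point over a large field, and let $V_j$ represent $\Phi(t_j)$. Choose splittings on the spindles whose primitives converge, and pass to the limit along a nonprincipal ultrafilter.

The limit $t$ of the $t_j$ is an integral point of $\cY$. Since the series defining $\Phi$ converge beyond $F$, the local system $V_\omega$ represents $\Phi(t)$. Its norm is harmonic of type $a$ by Lemma \ref{limit}, and the limits of the splittings are splittings. Hence $f(t)$ and $\varpi^{m\Pi_\gamma(a)}z_\gamma(V_\omega)$ are units with the same reduction. So for almost all $j$, the elements $f(t_j)$ and $\varpi^{m\Pi_\gamma(a)}z_\gamma(V_j)$ differ by less than their absolute values. These absolute values are then equal, and (\ref{abs}) gives a contradiction.
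\end{proof}

\section{$\Sigma_a$ smooth}

Let $\cA^{\mathrm{sm}}\subset\cA$ be the locus of smooth spectral curves. It is Zariski open and dense. Its curves are connected of genus $d/2$ \cite{BNR}, so its points are admissible. For any $a$, let $\widetilde\Sigma_a$ be the normalization of the reduced curve.

\begin{lem}\label{imm}
\textit{Let $T\subset\cA$ be a smooth locally closed subvariety over which the curves $\widetilde\Sigma_a$ form a smooth family, with locally constant multiplicities. Then the locally defined map $T\to H^1(\widetilde\Sigma_a,\mathbb R)$ given by the class of $\Re\lambda$ is an immersion.}
\end{lem}

\begin{proof}
The derivative of $[\lambda]$ along a tangent vector $\dot a$ is represented by the contraction of $d\lambda$ with a lift of $\dot a$ to the family. This does not depend on the lift, so it is a holomorphic form on $\widetilde\Sigma_a$. Away from $B$ it is the derivative of the sheets. If its real periods vanish, then it is zero, and so $\dot a=0$.
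\end{proof}

\begin{thm}\label{smooth}
\textit{If $\Sigma_a$ is smooth, then $\cS_a$ is a torsor under $H^1(\Sigma_a,\Gm)$, and Theorem \textup{\ref{main} (2)} holds at $a$.}
\end{thm}

\begin{proof}
We first prove the statement up to a number of connected components, and then compute this number for a general curve.

\textbf{Step 1}. Represent the $\gamma_i$ by paths as in Section 6. The torus $H^1(\Sigma_a,\Gm)$ acts on $\cS_a$ by multiplying the edge isomorphisms by a cocycle on $\Sigma_a$. For this we choose a homomorphic section from classes to cellular cocycles. The map $(\bar z_{\gamma_i})\colon\cS_a\to\Gm^d$ is equivariant, and the action on the target is simply transitive. Since $\cS_a$ is smooth of dimension $d$, it is a disjoint union of $N(a)\ge0$ copies of $\Gm^d$.

Apply Proposition \ref{near}, taking for $\cY$ the union of $N(a)$ copies of $\Gm^d$ over $O$. By Lemma \ref{imm}, $\Pi$ is a chart on a small neighborhood $U$ of $a$. By properness, after shrinking $U$, the set $h^{-1}(U)$ lies in the region where (\ref{period}) holds. That region also contains all points $z$ of each torus with $\log|z|\in\Pi(U)-\Pi(a)$.

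After rescaling the coordinates, $h^{-1}(U)$ is therefore the union of $N(a)$ copies of $\{\log|z|\in\Pi(U)\}$, with $\Pi\circ h=\log|z|$ on each. In particular, $N$ is locally constant. Since $\cA^{\mathrm{sm}}$ is connected, $N$ is constant.

\textbf{Step 2}. For general $a$, the cover $\Sigma_a\to C$ has only simple ramification. Indeed, $\omega_C$ has no base points, so a triple root at a given point of the surface $T^*C$ imposes three conditions on $a$. We show that $N(a)=1$ for such a curve.

At a vertex $v$, apply (\ref{inter}) with $\nu=1$, where the classes are the points of $\Sigma_a$ over $v$. The intervals $[\theta_0,\theta_0+\pi]$ and $[\theta_0+\pi,\theta_0+2\pi]$ have the same two end filtrations, so they give the same splitting. Hence $W_v$, with all its filtrations, is a canonical direct sum over these points.

An unramified point contributes a line. A ramification point has order $3/2$, and hence three critical directions. It contributes a plane $W$ with three distinct lines $\ell_1,\ell_2,\ell_3$. Such a configuration is unique up to isomorphism, and its automorphisms are scalars. Choose generators with $u_1+u_2+u_3=0$. The identifications $\ell_1\cong W/\ell_2\cong\ell_3\cong\cdots$ send $u_1\mapsto-u_3\mapsto u_2\mapsto-u_1$. So the graded pieces have monodromy $-1$ around this point.

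Thus Stokes data are equivalent to rank one local systems on the punctured curve $\Sigma_a$ with prescribed local monodromies. These are $-1$ at the ramification points, $\zeta^{\pm1}$ (with one sign) at the $r$ punctures over $\Delta_0$, and $1$ elsewhere. The number of ramification points is even, so the product is $1$. Such local systems exist and form one orbit of $H^1(\Sigma_a,k^\times)$. Therefore $N=1$.
\end{proof}

Since $h$ is proper and $\cA^{\mathrm{sm}}$ is dense, $h$ is surjective. In particular, $\cS_a$ is nonempty for every admissible $a$.

\section{$\Sigma_a$ singular}

Suppose that $\Sigma_a$ is not smooth. Then
\begin{equation}\label{genus}
b_1(\widetilde\Sigma_a)<d .
\end{equation}
Indeed, a component of degree $r_j$ over $C$ has arithmetic genus $r_j^2(g-1)+1$. If $\Sigma_a$ is not integral, the sum of these numbers is less than $r^2(g-1)+1$. If it is integral, normalization lowers the genus.

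\begin{thm}\label{conn}
\textit{For every admissible $a$, the fiber $h^{-1}(a)$ and the variety $\cS_a$ are connected.}
\end{thm}

\begin{proof}
The two assertions are equivalent by Theorem \ref{fiber}. Suppose that the fiber is disconnected. By properness, $h^{-1}(U)$ is disconnected for a small open ball $U$ around $a$. We may assume that all points of $U$ are admissible. By Theorem \ref{smooth}, $h^{-1}(U\cap\cA^{\mathrm{sm}})$ is connected. So there is a nonempty open and closed subset $\Omega\subset h^{-1}(U)$ such that $h(\Omega)$ misses $\cA^{\mathrm{sm}}$.

By generic smoothness, there is a filtration $\emptyset=\cA_{-1}\subset\cA_0\subset\dots\subset\cA_n=\cA$ by closed subvarieties with the following property. Each $\cA_j\setminus\cA_{j-1}$ satisfies the hypothesis of Lemma \ref{imm}, and the number of distinct sheets is constant on it. Let $j$ be minimal with $h(\Omega)\subset\cA_j$, and put $T=\cA_j\setminus\cA_{j-1}$. Replace $a$ by a point of $h(\Omega)\cap T$. Then $\Sigma_a$ is not smooth, and near $a$ the set $h(\Omega)$ lies in $T$.

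Take $\cY$ and $\Phi$ for this $a$, as in Proposition \ref{near}. Let $F'$ be a connected component of $F$ with $\Phi(F')\subset\Omega$, and choose a $K$-point $t_0\in F'$. Choose paths $\gamma_1,\dots,\gamma_b$ representing a basis of $H_1(\widetilde\Sigma_a,\mathbb Z)$, and lifts $f_i\in\mathcal O(\cY)$ of the $\bar z_{\gamma_i}$. By (\ref{genus}), there is a closed irreducible curve $\Gamma\subset\cY_K$ through $t_0$ on which all $f_i$ are constant.

The space $\Gamma^{\an}$ is connected, and it is not compact because $\Gamma$ is affine. So it has points $t\notin F$ arbitrarily close to $F'$. For such a point we have $\Phi(t)\in\Omega$, and $a'=h\Phi(t)$ is a point of $T$ close to $a$. Since $\Phi$ is injective, $a'\ne a$. On the other hand, $|f_i(t)|=1$ for all $i$, so (\ref{period}) shows that $a'$ and $a$ have the same real periods. This contradicts Lemma \ref{imm}.
\end{proof}

This completes the proof of Theorem \ref{main}.

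\begin{proof}[Proof of Corollary \ref{cor}]
The limit of $x\in\cR(K)$ consists of $a=h(x)$ and the reduction of $x$ in $\cS_a$. The fiber $h^{-1}(a)$ has a smooth formal model. So its reduction map is surjective, and its residue classes are open unit polydiscs. This proves (1).

The generic fiber of a smooth formal scheme with connected special fiber is contractible \cite[Theorem 5.2]{Ber2}. By Proposition \ref{near}, each fiber of $h$ has a fundamental system of affinoid neighborhoods, and coherent sheaves are acyclic on these. Since $h$ is proper, (2) follows.

Proper base change now gives $H^*(h^{-1}(U),\mathbb Z)=H^*(U,\mathbb Z)$ for every open $U\subset\cA$. A harmonic norm has type $0$ exactly when it is invariant under parallel transport. So the bounded representations form $h^{-1}(0)$. Taking $U=\cA\setminus\{0\}$ gives (3).
\end{proof}

\end{document}
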